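\documentclass[english]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem,hyperref}

\newtheorem{thrm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[equation]{Definition}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Str}{Str}
\DeclareMathOperator{\tors}{tors}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Conf}{\mathrm{Conf}}
\newcommand{\APL}{A_{\mathrm{PL}}}
\newcommand{\TwGra}{\operatorname{Tw}\mathtt{Gra}}
\newcommand{\Graphs}{\mathtt{Graphs}}
\newcommand{\GG}[1]{\mathtt{G}_{#1}}
\newcommand{\enV}{\mathtt{e}_{n}^{\vee}}
\newcommand{\EE}{\mathsf{E}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fj}{\mathfrak{j}}
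\newcommand{\ff}{\mathfrak{f}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\dsplit}{d_{\mathrm{split}}}
\newcommand{\dcontr}{d_{\mathrm{contr}}}

\begin{document}

\title{The Lambrechts--Stanley Conjecture over the Rationals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the Lambrechts--Stanley algebra is a rational model of the configuration spaces of any simply connected closed manifold. The manifold need not be smooth or triangulable. We moreover prove that Sullivan's rational homotopy type of configuration spaces is a homotopy invariant of closed orientable manifolds, whatever their fundamental group. Our proofs use graph complexes, but no configuration space integrals. We replace the integrals by a partition function supported on the diagonal, which we construct by obstruction theory.
\end{abstract}

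\tableofcontents

\section*{Introduction}

For a closed $n$-manifold $M$ and an integer $k\ge0$, let
\[ \Conf_k(M)\coloneqq\{x\in M^k\mid x_i\ne x_j\text{ for }i\ne j\}. \]
A homotopy equivalence of manifolds has no reason to be injective, and it is an old problem to decide how much of $\Conf_k(M)$ is determined by the homotopy type of $M$. Two lens spaces show that the whole homotopy type is not~\cite{LoS05}. This paper solves the rational version of the problem~\cite[\S39, Problem 8]{FHT01}.

Lambrechts and Stanley proposed a precise answer for simply connected manifolds. They showed that $M$ has a rational model $A$ which is a commutative differential graded algebra (CDGA) with Poincar\'e duality~\cite{LS08a}. They built from $A$ a finite-dimensional CDGA $\GG A(k)$, and conjectured that it is a rational model of $\Conf_k(M)$~\cite{LS08b}.

\begin{thrm}[Theorem~\ref{thm.Abis}]\label{thm.A}
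Let $M$ be a closed connected orientable topological manifold of dimension at least $3$ with $H^1(M;\Q)=0$, and let $A$ be any rational Poincar\'e duality model of $M$. Then $\GG A(k)$ is a rational model of $\Conf_k(M)$ for all $k$. The quasi-isomorphisms are compatible with permuting and forgetting points.
\end{thrm}

The $2$-sphere is covered by a theorem of Kriz~\cite{Kri94}, so the conjecture holds in full.

\begin{coro}[Corollary~\ref{cor.main}]
The rational homotopy type of a simply connected closed topological manifold $M$ determines that of $\Conf_k(M)$ for all $k$.
\end{coro}

For homotopy invariance we can remove the hypothesis on the fundamental group altogether. We write $\APL$ for Sullivan's rational polynomial forms~\cite{Sul77}.

\begin{thrm}[Theorem~\ref{thm.Bbis}]\label{thm.B}
Let $M$ and $M'$ be homotopy equivalent closed connected orientable topological manifolds. Then the CDGAs $\APL(\Conf_k(M))$ and $\APL(\Conf_k(M'))$ are quasi-isomorphic for all $k$, compatibly with permuting and forgetting points.
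\end{thrm}

This does not contradict~\cite{LoS05}, where configuration spaces are told apart by their universal covers.

Over $\Q$, the Lambrechts--Stanley model was known for smooth complex projective varieties~\cite{Kri94,Tot96}, and for $k=2$ when $M$ is $2$-connected~\cite{LS04} or simply connected and even-dimensional~\cite{Cor15}. Idrissi~\cite{Idr19} proved the conjecture over $\R$ for smooth manifolds, and Campos--Willwacher~\cite{CW23} also proved real homotopy invariance for simply connected smooth manifolds. Willwacher~\cite{Wil23} then obtained rational graph models for parallelized manifolds, through an obstruction theory for operadic comodules. More recently, Cirici--Horel~\cite{CH26} gave tame models for varieties of Tate type, and Idrissi~\cite{Idr26} proved integral homotopy invariance for at most $c$ points in a $c$-connected smooth manifold. To our knowledge, Theorem~\ref{thm.B} is new even over $\R$ and for smooth manifolds.

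The proofs of~\cite{Idr19,CW23} follow Kontsevich~\cite{Kon99,LV14}: a complex of labeled graphs is mapped to differential forms by integrals. These integrals are the reason for the real coefficients and the smooth structure. We keep the graphs, and the degree count of these papers, but we discard the integrals. The graph complex depends on a ``partition function'' $Z$. We observe that if $Z$ is supported on the diagonals, then the graph complex localizes to a sheaf of CDGAs on $M^k$. This sheaf resolves $\Q$ over $\Conf_k(M)$, so the comparison with forms is just a restriction of sections.

It remains to construct such a local $Z$. For degree reasons the only obstruction comes from graphs with one loop. We identify it with a trace, and we show that it vanishes by computing this trace one simplex at a time. When $H^1(M;\Q)\neq0$, the same graphs carry a secondary invariant. We show that a homotopy equivalence can only change this invariant through Whitehead groups of torsion-free nilpotent groups, which are zero.

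Several ingredients come from elsewhere. Obstruction theory with operations supported near the diagonal is used by Wilson~\cite{Wls07} and Johnson-Freyd~\cite{JF14,JF16}, and our families with shrinking support are a version of the latter's quasilocal operations. The direct image of the constant sheaf along $\Conf_k(M)\subset M^k$ is the basic object of~\cite{Tot96,CH26}. The calculus of traces is Quillen's~\cite{Qui88}. Related links between one-loop terms, traces and torsion appear in~\cite{NSa24,NSt26}.

\medskip\noindent\emph{Applications.}
Since Theorem~\ref{thm.A} is equivariant, $\GG A(k)^G$ is a rational model of $\Conf_k(M)/G$ for every subgroup $G\subset\Sigma_k$. This includes unordered configuration spaces, and Theorem~\ref{thm.B} passes to the same quotients. We also obtain a rational graph model for every closed orientable topological manifold of dimension at least $3$ (Theorems~\ref{thm.exists} and~\ref{thm.model}).

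\medskip\noindent\emph{Roadmap.}
Section~\ref{sec.back} fixes conventions and algebraic tools. In Section~\ref{sec.graphs} we study graph complexes and their dependence on the partition function. In Section~\ref{sec.local} we construct local partition functions. In Section~\ref{sec.sheaf} we compare graphs with forms and prove Theorem~\ref{thm.A}. Section~\ref{sec.pi} contains the proof of Theorem~\ref{thm.B}, and Section~\ref{sec.outlook} lists what we leave open. A short glossary closes the paper.

\section{Background and conventions}\label{sec.back}

\subsection{CDGAs and models}

We work over $\Q$ with cohomologically $\Z$-graded complexes and the Koszul sign rule. We write $E^\vee$ for the graded dual of $E$, and $E[1]^i=E^{i+1}$. A \textbf{model} of a space is a CDGA quasi-isomorphic to its algebra $\APL$. Sullivan algebras are cofibrant among $\Z$-graded CDGAs, so allowing negative degrees in zigzags does not change this notion.

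For a finite set $S$, let $\Conf_S(M)\subset M^S$ be the space of injections. An \textbf{FI-CDGA} is a functor from finite sets and injections to CDGAs; an example is $\APL(\Conf(M))\colon S\mapsto\APL(\Conf_S(M))$. Between FI-CDGAs, the symbol $\simeq$ denotes a zigzag of natural quasi-isomorphisms.

\subsection{The Lambrechts--Stanley CDGAs}

A \textbf{Poincar\'e duality CDGA} is a finite-dimensional connected CDGA $A$ with a chain map $\varepsilon_A\colon A\to\Q[-n]$ such that the pairing $\varepsilon_A(ab)$ is nondegenerate. Choose homogeneous bases with $\varepsilon_A(a_ia_j^*)=\delta_{ij}$ and let $\Delta_A=\sum(-1)^{|a_i|}a_i\otimes a_i^*$. This is a cocycle, and it is \textbf{symmetric}, by which we always mean that the transposition multiplies it by $(-1)^n$.

The algebra $\enV(S)=H^*(\Conf_S(\R^n))$ is generated by classes $\omega_{uv}=(-1)^n\omega_{vu}$ of degree $n-1$, subject to $\omega_{uv}^2=0$ and the Arnold relations $\omega_{uv}\omega_{vw}+\omega_{vw}\omega_{wu}+\omega_{wu}\omega_{uv}=0$~\cite{Coh76}. Using subscripts for tensor positions, set
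\[ \GG A(S)\coloneqq A^{\otimes S}\otimes\enV(S)/(a_u\omega_{uv}=a_v\omega_{uv}),\qquad d\omega_{uv}=(\Delta_A)_{uv}. \]
The underlying algebra $\GG H(S)$ makes sense for any graded commutative algebra $H$. A monomial in the $\omega_{uv}$ determines a partition $\pi$ of $S$ into connected components. The monomials with partition $\pi$ span a space $\enV\langle\pi\rangle$ of dimension $\prod_{B\in\pi}(\#B-1)!$, and
\begin{equation}\label{eq.dim}
\GG H(S)=\bigoplus_\pi H^{\otimes\pi}\otimes\enV\langle\pi\rangle,\qquad \dim\GG H(S)=\prod_{i=0}^{\#S-1}(\dim H+i).
\end{equation}

\subsection{Obstruction theory}

Let $\fg=\prod_{w\ge1}\fg_w$ be a dg Lie algebra whose bracket adds the \textbf{weights} $w$, with differential $\delta=\delta_0+\delta_1+\delta_2$, where $\delta_i$ raises the weight by $i$. For $z\in\fg^1$ put $F(z)=\delta z+\frac12[z,z]$ and $\delta_z=\delta+[z,-]$. The element $z$ is Maurer--Cartan if $F(z)=0$. An element $\lambda\in\fg^0$ acts on Maurer--Cartan elements by the gauge transformation
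\[ e^\lambda\cdot z=z-\delta_z\lambda-\tfrac12[\lambda,\delta_z\lambda]-\cdots. \]
Replacing $\lambda$ by $r\lambda$ gives a \textbf{homotopy}, that is, a Maurer--Cartan element with coefficients in $\Q[r,dr]$ in each weight.

Suppose that $F(z)$ has weight $\ge3$, and let $\fj=\prod_{w\ge3}\fj_w$ be a dg ideal. Then $\delta'=\delta_1+[z_1,-]$ induces a differential on $H(\fj,\delta_0)$. We denote its cohomology in degree $i$ by $\mathcal O^i(\fj)$.

\begin{lem}\label{lem.obs}
\begin{enumerate}[label=(\alph*)]
\item If $F(z)\in\fj$ has weight $\ge p$ and $\mathcal O^2(\fj)=0$, then $z$ becomes Maurer--Cartan after adding an element of $\fj$ of weight $\ge p-1$.
\item Let $z,z'$ be Maurer--Cartan, with $z'-z\in\fj$ of weight $\ge p$. Then $(z'-z)_p$ defines a class in $\mathcal O^1(\fj)$. If this class is zero, a gauge transformation of weight $\ge p-1$ makes $z'$ agree with $z$ in weights $\le p$. In particular, $z$ and $z'$ are gauge equivalent if $\mathcal O^1(\fj)=0$.
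\end{enumerate}
\end{lem}

\begin{proof}
We may assume $p\ge3$. Let $x=F(z)$ in case (a) and $x=z'-z$ in case (b). Then $\delta_zx=0$, respectively $\delta_zx=-\frac12[x,x]$. In both cases $\delta_0x_p=0$ and $\delta'x_p=-\delta_0x_{p+1}$, so $x_p$ defines a class. If it vanishes, then $x_p=\delta'a+\delta_0b$ with $a\in\fj_{p-1}$, $\delta_0a=0$ and $b\in\fj_p$. Replace $z$ by $z-a-b$, respectively $z'$ by $e^{a+b}\cdot z'$. The nonlinear terms have weight $>p$, so the new $x$ has weight $>p$. The iteration converges weight by weight.
\end{proof}

\subsection{Families}

A \textbf{family} in a complex $E$ is a germ at $t=\infty$ of a piecewise polynomial $E$-valued form on the half-line. Explicitly, it is a sequence $x_\nu\in\Q[t,dt]\otimes E$, where $x_\nu$ lives on $[\nu,\nu+1]$ and has the same value as $x_{\nu+1}$ at $t=\nu+1$. Sequences which agree for large $\nu$ are identified. Families form a complex $E^\sharp$. The functor $E\mapsto E^\sharp$ is exact, and the inclusion of the constant families $E\to E^\sharp$ is a quasi-isomorphism, by integration in $t$. Multilinear maps extend to families.

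\subsection{Traces}

Let $R$ be a CDGA and $E$ a complex. The bar construction of $R$ makes $\prod_{m\ge0}\Hom(R[1]^{\otimes m},\End E)$ into a dg algebra under convolution. We call $m$ the arity. Let $\ff(R,E)$ be the subalgebra of elements of arity $\ge1$ whose components $R^{\otimes m}\otimes E\to E$ have finite rank. We also view it as a Lie algebra, weighted by arity.

Let $C(R)=\bigoplus_{m\ge2}(R[1]^{\otimes m})_{\Z/m}$ be the part of length $\geq2$ of Connes' cyclic complex. It is a direct summand because $R$ is commutative. Filtering by length shows that $C$ preserves quasi-isomorphisms. Note that $C(\Q)$ is concentrated in degrees $\le-2$. Using the supertrace, define
\[ \tr\colon\ff(R,E)\to C(R)^\vee,\qquad \tr(Y)(a_1,\dots,a_m)=\sum_{i}\pm\Str Y(a_i,\dots,a_m,a_1,\dots,a_{i-1}). \]
The sum over rotations is a chain map from the cyclic complex to the bar construction, and it is a cotrace~\cite{Qui88}. Hence $\tr$ is a chain map which kills commutators. It follows that $\tr T$ is a cocycle when $T$ is Maurer--Cartan, and that
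\begin{equation}\label{eq.trgauge}
\tr(e^\lambda\cdot T)=\tr T-\delta\tr\lambda.
\end{equation}

If $E$ is an $R$-module, the action is an element $L$ of arity one with $\delta L+L^2=0$. Let $h$ be an endomorphism of $E$ of degree $-1$ and put $P=1-[d,h]$. Then
\begin{equation}\label{eq.hL}
\delta(hL)=(1+hL)L-PL,
\end{equation}
and differentiating the inverse of $1+hL$ shows that
\begin{equation}\label{eq.T}
T(h)\coloneqq PL(1+hL)^{-1}\quad\text{satisfies}\quad\delta T(h)+T(h)^2=0.
\end{equation}
Its components are $\pm Pa_1ha_2\cdots ha_m$. We call $h$ a \textbf{parametrix} if $P$ has finite rank; in this case $T(h)\in\ff(R,E)$.

\section{Labeled graphs and partition functions}\label{sec.graphs}

In this section $n\ge3$, and $R$ is a CDGA whose cohomology $H$ is connected and finite-dimensional.

\subsection{The graph complexes}

We recall the graph complexes of~\cite[Section 3]{Idr19}, with explicit signs. Let $\tau\in R\otimes R$ be a symmetric cocycle of degree $n$. A \textbf{graph} with external vertices $S$ and internal vertices $I$ is a monomial in
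\[ R^{\otimes(S\sqcup I)}\otimes\Q[e_{uv}]_{u\ne v\in S\sqcup I}\cdot\prod_{v\in I}s_v. \]
Here the edges $e_{uv}=(-1)^ne_{vu}$ have degree $n-1$, the symbols $s_v$ have degree $-n$, and everything is graded commutative. Graphs modulo renaming of internal vertices span an algebra $\TwGra_R(S)$, whose product glues along $S$. Its differential is $d_R+\dsplit+\dcontr$. The term $\dsplit$ is the derivation $e_{uv}\mapsto\tau_{uv}$. The term $\dcontr$ is the sum, over unordered pairs $\{u,v\}$ with $v$ internal, of the operators
\[ e_{uv}s_v\,\Gamma\longmapsto\Gamma|_{v=u}\qquad(\Gamma\text{ not containing }e_{uv}), \]
extended by zero when $u$ and $v$ are not joined by exactly one edge. Contractions anticommute with each other and with $d_R+\dsplit$. For multiple edges, which only exist for odd $n$, this uses that the product of $R$ then kills symmetric tensors.

The algebra $\TwGra_R(\varnothing)$ is free on connected graphs, and its differential is at most quadratic. Hence the linear forms on connected graphs, shifted by one, form a dg Lie algebra $\fg$. The bracket is dual to the splitting of bridges. We give the weight $v+2g$ to a connected graph with $v$ vertices and first Betti number $g$. Then $\delta_0$ comes from $d_R$, $\delta_1$ from $\dcontr$, and $\delta_2$ from splitting the edges which are not bridges.

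A \textbf{partition function} is a Maurer--Cartan element $Z\in\fg$, or equivalently a CDGA morphism $\TwGra_R(\varnothing)\to\Q$. Replacing each component $\gamma$ without external vertices by $Z(\gamma)$ defines a quotient FI-CDGA $\Graphs^Z_R$. It is spanned by the \textbf{reduced} graphs, which have no such components. The weight one part of $Z$ is a chain map $\varepsilon(a)=Z(s_va_v)$. Evaluating an isolated internal vertex by $\varepsilon$ defines an operator
\[ P\colon R\to R,\qquad P(a)_u=-\tau_{uv}s_va_v. \]

\begin{defin}
The pair $(\tau,Z)$ is \textbf{normalized} if $P$ induces the identity of $H$.
\end{defin}

In this case $\varepsilon(ab)$ is a nondegenerate pairing on $H$, and $[\varepsilon]$ determines $[\tau]$.

Each formula above is a finite sum of multilinear operations, so all the definitions extend to families. Then $\tau\in(R\otimes R)^\sharp$, a graph with vertex set $V$ has its label in $(R^{\otimes V})^\sharp$, and the components of elements of $\fg$ lie in $((R^{\otimes V})^\vee)^\sharp$. \emph{From now on we use families, unless a pair is said to be constant.} For homotopies we further tensor with $\Q[r,dr]$.

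\subsection{The homology of edge contraction}

Consider graphs labeled by $H$. Let $\partial$ be the part of $\dcontr$ which contracts the edges with no univalent internal endpoint. Connected graphs without external vertices come in three types: \textbf{paths} (including the single vertex), \textbf{polygons}, and \textbf{branched} graphs, which have a vertex of valence $\ge3$. The differential $\partial$ preserves the types.

Call an internal vertex \textbf{trivial} if it is bivalent and labeled by $1$. Call a graph \textbf{degenerate} if it has a trivial vertex or a univalent internal vertex. The next three lemmas adapt arguments from~\cite{LV14,Wil15,Idr19,CW23}.

\begin{lem}\label{lem.deg}
Consider either the reduced graphs on $S$, or the connected graphs of weight $\ge3$ other than polygons with only trivial vertices. In both cases the degenerate graphs span a $\partial$-acyclic subcomplex.
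\end{lem}

\begin{proof}
Univalent internal vertices survive under $\partial$. In their absence, the two contractions which remove a given trivial vertex cancel. So we have a subcomplex.

Filter by the number of nontrivial vertices. A graph is obtained from a core without trivial vertices, possibly with loop edges, by placing $m$ trivial vertices on each edge. The associated graded complex of all graphs is a sum over cores. Each summand is a tensor product of one complex per edge, modulo the finite automorphism group of the core. The complex of an edge has one generator for each allowed $m$, and its differential is an alternating sum of equal terms. There are three cases.
\begin{itemize}[nosep]
\item For an edge with exactly one univalent internal end, $m\ge0$ and the differential is nonzero exactly for odd $m$. This complex is acyclic.
\item For a loop edge, or an edge with two univalent internal ends, $m\ge1$ and the differential is nonzero exactly for even $m$. This complex is acyclic.
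\item For any other edge, we get the previous complex plus a summand for $m=0$.
\end{itemize}
Only the nondegenerate graphs survive.
\end{proof}

\begin{lem}\label{lem.count}
The $\partial$-homology of connected graphs of weight $\ge3$ has the following properties.
\begin{enumerate}[label=(\alph*),nosep]
\item For paths it is zero.
\item For branched graphs it lies in degrees $\ge n-3$.
\item If $H^1=0$, it vanishes in degree $0$ for polygons. Its degree $0$ part for branched graphs lies in the summand where all labels are $1$.
\end{enumerate}
\end{lem}

\begin{proof}
Paths are degenerate, and a polygon with $m$ vertices, all trivial, has degree $-m$. Take a nondegenerate graph with Betti number $g$ and $v$ vertices, of which $b$ are bivalent. Let $\ell$ be the total degree of its labels. Since $v-b\le2g-2$, its degree is
\[ (n-1)(g-1)-v+\ell\ \ge\ (n-3)(g-1)+\ell-b. \]
We have $\ell\ge b$, and $g\ge2$ if the graph is branched. If $H^1=0$ then $\ell\ge2b$, so that $\ell-b>0$ unless $\ell=0$.
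\end{proof}

\begin{lem}\label{lem.rooted}
Send $e_{uv}$ to $\omega_{uv}$, and graphs with internal vertices to zero. This defines a quasi-isomorphism from the reduced $H$-labeled graphs on $S$, with differential $\partial$, to $(\GG H(S),0)$.
\end{lem}

\begin{proof}
The contractions at a single internal vertex of valence $\ge2$ add up to zero in $\GG H(S)$, by the Arnold relations and $a_u\omega_{uv}=a_v\omega_{uv}$ (see~\cite[Section 4.1]{Idr19}). So we have a chain map. It is onto in homology because graphs without internal vertices are cycles. It remains to compare dimensions, and we may work modulo degenerate graphs.

Fix $u\in S$. The graphs in which $u$ is isolated form a subcomplex. So do those in which $u$ is univalent, labeled by $1$, and attached to an external vertex. Together they give $\dim H+\#S-1$ copies of the complex for $S\setminus\{u\}$. The quotient is $Q_1\oplus Q_2$. In $Q_1$ the vertex $u$ is univalent, labeled by $1$, and attached to an internal vertex. In $Q_2$ it has valence $\ge2$, or valence $1$ and a label of positive degree. Contracting the edge at $u$ is an isomorphism $Q_1\to Q_2$. It is the only part of $\partial$ which remains if we filter by the number of internal vertices, lowered by one on $Q_1$. So the quotient is acyclic, and we conclude by induction and~\eqref{eq.dim}.
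\end{proof}

Now let $(\tau,Z)$ be a normalized pair. Filter $\Graphs^Z_R(S)$ by twice the number of edges minus the number of internal vertices. This number is nonnegative, so the spectral sequence converges. Contraction lowers it by $1$. Splitting off a component $\gamma$ without external vertices lowers it by the weight of $\gamma$, and any other splitting lowers it by $2$. At a univalent internal vertex labeled by $a$, contraction and splitting add up to $a-P(a)$, which is zero in cohomology. Therefore
\begin{equation}\label{eq.ss}
\EE^1\Graphs^Z_R(S)=(\text{reduced $H$-labeled graphs},\partial),\qquad\EE^2=\GG H(S).
\end{equation}
For the same reason, $(H(\fg,\delta_0),\delta')$ is dual in weights $\ge3$ to the complex of Lemma~\ref{lem.count}. Thus the obstruction groups $\mathcal O^i$ are dual to $\partial$-homology in degree $1-i$.

\subsection{Comparing partition functions}

Let $A$ be a Poincar\'e duality CDGA. Let $Z_A$ be $(-1)^{n+1}\varepsilon_A$ on the single vertex, and zero on the other connected graphs. For $\tau=\Delta_A$ one finds $P=1$. The Maurer--Cartan equation only needs to be checked on graphs with at most one edge, where it says $\varepsilon d=0$ and $\varepsilon(a(b-Pb))=0$. So $(\Delta_A,Z_A)$ is a constant normalized pair.

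\begin{prop}[Compare {\cite[Section 4]{Idr19}}]\label{prop.GA}
There is a natural quasi-isomorphism $\Graphs_A^{Z_A}\to\GG A$.
\end{prop}

\begin{proof}
Use the formula of Lemma~\ref{lem.rooted}. A term of the differential which removes all the internal vertices is either multiplied by a zero value of $Z_A$, or comes from a graph with one internal vertex. The latter terms cancel, by $P=1$ if the vertex is univalent and as in Lemma~\ref{lem.rooted} otherwise. So we have a CDGA morphism. Give $\omega_{uv}$ the filtration degree $2$. By~\eqref{eq.dim} and~\eqref{eq.ss}, the morphism is an isomorphism on $\EE^2$.
\end{proof}

We use three operations on normalized pairs.
\begin{itemize}
\item \emph{Pullback.} Let $\rho\colon R'\to R$ be a surjective quasi-isomorphism, and let $\iota$ be a section of complexes. Then $((\iota\otimes\iota)\tau,Z\circ\rho)$ is a normalized pair on $R'$.
\item \emph{Translation.} Let $\beta\in(R\otimes R)^\sharp$ be symmetric of degree $n-1$. The substitution $\theta_\beta(e_{uv})=e_{uv}+\beta_{uv}$ commutes with $\dcontr$; for multiple edges this holds because the product kills $\beta$. So $(\tau+d\beta,Z\circ\theta_\beta)$ is a normalized pair.
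\item \emph{Gauge transformations} of $Z$.
\end{itemize}
An \textbf{equivalence} is a composite of translations and gauge transformations. Both are realized by homotopies of pairs, using $r\beta$ and $r\lambda$.

\begin{lem}\label{lem.inv}
Up to $\simeq$, the FI-CDGA $\Graphs_R^Z$ is unchanged by pullbacks, by equivalences, and by regarding a constant pair as a family.
\end{lem}

\begin{proof}
The map induced by $\rho$, the two evaluations of a homotopy, and the inclusion of constant families are isomorphisms on the page $\EE^1$ of~\eqref{eq.ss}.
\end{proof}

The paths generate a sub-CDGA of $\TwGra_R(\varnothing)$, and so do the paths and polygons. Restriction to these graphs defines two quotient Lie algebras of $\fg$. In the second one, the forms supported on polygons are central.

\begin{prop}\label{prop.rigid}
Let $(\tau,Z)$ and $(\tau',Z')$ be normalized pairs on $R$ with $[\varepsilon]=[\varepsilon']$.
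\begin{enumerate}[label=(\alph*),nosep]
\item After applying an equivalence to the second pair, $\tau'=\tau$ and $Z'=Z$ on paths.
\item Assume that this holds and that $n\ge4$. If $H^1=0$, or if $Z'=Z$ on polygons, then $Z$ and $Z'$ are gauge equivalent.
\end{enumerate}
\end{prop}

\begin{proof}
We have $[\tau]=[\tau']$, so a translation gives $\tau'=\tau$. A gauge transformation of weight $1$ then gives $\varepsilon'=\varepsilon$. Now $(Z'-Z)_2$ is a $\delta_0$-cocycle on the graph with one edge. Translation by a cocycle $\alpha$ changes it by $\pm(\varepsilon\otimes\varepsilon)(\alpha\cdot-)$, and every class has this form since the pairing on $H$ is nondegenerate. So we can make $(Z'-Z)_2$ exact, and then zero by a gauge transformation. We finish (a) by applying Lemmas~\ref{lem.obs}(b) and~\ref{lem.count}(a) to the Lie algebra of paths, and lifting the resulting gauge transformation to $\fg$. Part (b) follows from Lemmas~\ref{lem.obs}(b) and~\ref{lem.count}(b,c).
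\end{proof}

\subsection{Polygons as traces}\label{sec.poly}

Suppose that a normalized pair $(\tau,Z)$ is given on paths only. Let $W$ be the complex of paths with one external vertex $0$, placed at an end. It is an $R$-module through the label of $0$, and it contains $R$ as the path with no edge. For $w\in W$, let $w_v$ be $w$ with the vertex $0$ renamed $v$, and put $h(w)=e_{0v}s_vw_v$. Contracting and splitting the new edge gives
\[ [d,h]=1-P,\qquad P(w)=-\tau_{0v}s_vw_v, \]
where the detached path is evaluated by $Z$. This operator extends the previous $P$, and its image lies in the span of the first tensor factors of $\tau$. Hence~\eqref{eq.T} restricts to a Maurer--Cartan element $T_Z$ of $\ff(R,R)$, whose components are families.

Define $\kappa$ from $C(R)$ to polygons by closing up the path $(-hL)^m(a_1,\dots,a_m)$:
\[ \kappa(a_1,\dots,a_m)=\pm(e_{m1}s_1a_1)(e_{12}s_2a_2)\cdots(e_{m-1,m}s_ma_m). \]
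Cyclic words are oriented polygons, so $\kappa$ identifies the polygons with the coinvariants of $C(R)$ under reflection.

\begin{lem}\label{lem.poly}
The map $\kappa$ takes the differential of $C(R)$ to $d_R+\dcontr$, and $Z\circ\dsplit\circ\kappa=\tr T_Z$. Thus the extensions of $Z$ to polygons correspond, through $y=Z\circ\kappa$, to the reflection-invariant solutions of $\delta y=\tr T_Z$.
\end{lem}

\begin{proof}
Differentiate each factor $-hL$ by~\eqref{eq.hL}. The term $L$ contracts the edge, the term $hL^2$ is the bar differential, and the term $PL$ splits the edge. After closing up, the terms of the first two kinds cancel in pairs, which is the first claim. (For $m=2$, both contraction and the cyclic bar differential vanish.) The terms of the third kind are the closures of $PL(-hL)^{m-1}$ over all rotations. Closing up inserts the first factor of $\tau$ as the input of this finite rank operator, so evaluation by $Z$ gives its supertrace.
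\end{proof}

\section{Local partition functions}\label{sec.local}

Let $M$ be a closed connected oriented topological manifold of dimension $n\ge3$, and put $H=H^*(M)$.

\subsection{Forms and supports}\label{sec.supp}

For a finite simplicial complex $X$, let $\Omega(X)$ be the CDGA of rational forms which are polynomial on some subdivision with rational vertices. It is a model of $X$, and restriction to a subcomplex is surjective.

By Kirby--Siebenmann~\cite[Essay III, \S4]{KS77}, $M$ has a normal disk bundle $X\to M$ in some Euclidean space whose total space is triangulable. We fix a triangulation and set $\Omega=\Omega(X)$. Let $X_\nu$ be the $\nu$th barycentric subdivision. The images in $M$ of its simplices have diameters tending to zero.

Let $V$ be a finite set. Products of barycentric coordinates give partitions of unity in $(\Omega^0)^{\otimes V}$ subordinate to any open cover of $M^V$. Let $E$ be a dg-module over $\Omega^{\otimes V}$. An element of $E$ \textbf{vanishes near} $x\in M^V$ if it is killed by a function equal to $1$ over a neighborhood of $x$. The quotients by these elements are the stalks of a complex of sheaves $\tilde E$ on $M^V$. By partitions of unity, $\tilde E$ is soft and its global sections are $E$. Manifolds have finite cohomological dimension. So sections of $\tilde E$ over open or closed subsets compute hypercohomology, even if $E$ is unbounded~\cite[Chapters II--III]{KaS90}.

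The sheaf of $\Omega^{\otimes V}$ resolves $\Q$, because $X\to M$ is proper with contractible fibers. The sheaf of $(\Omega^{\otimes V})^\vee$ assigns to an open set the dual of the compactly supported sections of this resolution. It is therefore quasi-isomorphic to $\Q[n\#V]$.

\begin{lem}\label{lem.supp}
The map $E\to E^\sharp$ is a quasi-isomorphism on each stalk. For a closed set $D\subset M^V$, the elements of $E^\sharp$ supported in $D$ compute the local cohomology $H^*_D(M^V;\tilde E)$.
\end{lem}

\begin{proof}
Let $I_U\subset E$ consist of the elements which vanish on the open set $U$. The stalks of $E$ and $E^\sharp$ at $x$ are the colimits of $E/I_U$ and $(E/I_U)^\sharp$ over $U\ni x$. This gives the first claim.

For the second, it suffices to extend to $M^V$ any section $\phi$ of the sheaf of $E^\sharp$ over $U=M^V\setminus D$. Take a partition of unity $(f_i)_{i\ge1}$ on $U$, and functions $g_i$ equal to $1$ near the support of $f_i$, all with compact supports forming a locally finite collection in $U$. Represent $f_i\phi\in E^\sharp$ by a form $\phi_i$ on the half-line which is zero for $t\le i$. Then $\sum g_i\phi_i$ is a finite sum on each interval, so it defines a family. It restricts to $\phi$ by local finiteness.
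\end{proof}

\begin{defin}
A family is \textbf{local} if it is supported on the small diagonal of $M^V$. Equivalently, the support of its $\nu$th term lies in any given neighborhood of this diagonal for large $\nu$. A pair $(\tau,Z)$ is local if $\tau$ and all the components of $Z$ are.
\end{defin}

Inserting a fine partition of unity shows that locality is preserved when two families are composed or multiplied along at least one variable. Lemma~\ref{lem.supp} and the Thom isomorphism give the cohomology in degree $i$ of local families:
\begin{equation}\label{eq.loccoh}
\begin{array}{c|ccc}
E&\Omega\otimes\Omega&(\Omega^{\otimes V})^\vee&\Omega\otimes(\Omega^{\otimes V})^\vee\\\hline
H^i&H^{i-n}(M)&H_{-i}(M)&H^i(M)
\end{array}
\end{equation}
In each case, \emph{forgetting locality is injective on cohomology}. Indeed, by Poincar\'e duality it is the map induced on homology by a diagonal embedding of $M$.

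Let $C_M$ be the quotient of $C(\Omega)$ by the tensors which vanish near the small diagonal. Local cochains on $C(\Omega)$ define maps $C_M\to\Q^\sharp$. In each length this is a quasi-isomorphism, since before taking invariants both sides compute the subspace $H_*(M)\subset H_*(M^m)$. The filtration by length is complete, so
\begin{equation}\label{eq.germ}
H^i(\text{local cochains on }C(\Omega))\cong H^{-i}(C_M)^\vee.
\end{equation}

\subsection{Traces on a triangulation}\label{sec.carried}

Let $Y$ be a finite simplicial complex. An operator $h$ on $\Omega(Y)$ is \textbf{carried} by $Y$ if $(ha)|_\sigma$ depends only on $a|_\sigma$, for every simplex $\sigma$.

Carried parametrices exist. Indeed, the forms and the simplicial cochains of the simplices are bounded complexes of presheaves on the face poset. These presheaves are injective, because restriction to the boundary of a simplex is surjective. Integration is a quasi-isomorphism between the two complexes, hence a homotopy equivalence. This yields a carried $h$ such that $1-[d,h]$ factors through the simplicial cochains of $Y$.

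Any two carried parametrices $h,h'$ are joined by the carried parametrix
\begin{equation}\label{eq.interp}
(1-r)h+rh'+dr\cdot h(h'-h)
\end{equation}
over $\Q[r,dr]$, since $[d,h(h'-h)]\equiv h'-h$ modulo operators of finite rank.

\begin{lem}\label{lem.cells}
Let $h$ be a carried parametrix and $T_Y=T(h)$. Then $\tr T_Y=\delta y_Y$, with $y_Y=\sum_\sigma y_\sigma$ and $y_\sigma$ a cochain on $C(\Omega(\sigma))$.
\end{lem}

\begin{proof}
The components of $T_Y$ preserve the filtration of $\Omega(Y)$ by vanishing on skeleta. So $\tr T_Y$ is the sum of the traces on the subquotients $\Omega(\sigma,\partial\sigma)$. Each of these is a cocycle of degree $1$ on $C(\Omega(\sigma))$. This complex is quasi-isomorphic to $C(\Q)$, which vanishes in degrees $\ge-1$. So the cocycle has a primitive $y_\sigma$, unique up to a coboundary.
\end{proof}

Choose a parametrix carried by $X_\nu$ for each $\nu$, and interpolate by~\eqref{eq.interp}. The result is carried by $X_\nu$ on $[\nu,\nu+1]$. It therefore defines a \emph{local} Maurer--Cartan element $T_X$ of $\ff(\Omega,\Omega)$, with value $T_{X_\nu}$ at $t=\nu$.

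\begin{lem}\label{lem.trace}
Let $T$ be a local Maurer--Cartan element of $\ff(\Omega,\Omega)$ whose component of arity one induces the same map as $L$ on cohomology. Then $T_X=e^\lambda\cdot T$ for a local $\lambda$, and $\tr T$ is the coboundary of a local cochain.
\end{lem}

\begin{proof}
By~\eqref{eq.loccoh}, the $\delta_0$-cohomology of local elements of degree $1$ and arity $m$ is $H^{1-m}(M)$. For $m=1$ the difference $T-T_X$ is exact, hence exact among local elements. For $m\ge2$ the group is zero. So we can construct $\lambda$ one arity at a time.

By~\eqref{eq.trgauge} and~\eqref{eq.germ}, it remains to show that $(\tr T_X)(\xi)=0$ when $\xi\in C(\Omega)$ has degree $-1$ and $d\xi$ vanishes near the diagonal. This value is a closed element of degree $0$ of $\Q^\sharp$, that is, a constant. At $t=\nu$ it equals $\pm y_{X_\nu}(d\xi)$. For large $\nu$ the chain $d\xi$ restricts to zero on every simplex of $X_\nu$, so the constant is zero.
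\end{proof}

\subsection{Existence}

\begin{thrm}\label{thm.exists}
Let $\varepsilon\colon\Omega\to\Q[-n]$ represent a nonzero multiple of the fundamental class of $M$. Then there is a local normalized pair $(\tau,Z)$ on $\Omega$ with $Z_1=\varepsilon$. Moreover, any local normalized solution of the Maurer--Cartan equation on paths and polygons extends to a local partition function.
\end{thrm}

\begin{proof}
The class in $H\otimes H$ required by normalization is a nonzero multiple of the diagonal class, which is the image of the Thom class. By~\eqref{eq.loccoh} it has a local representative $\tau$, which we symmetrize. The local elements of $\fg$ then form a dg Lie subalgebra $\fg^\loc$.

By~\eqref{eq.loccoh}, $H(\fg^\loc,\delta_0)$ is dual to $H\otimes(\text{unlabeled connected graphs})$, and its injection into $H(\fg,\delta_0)$ is dual to multiplying all the labels. So in weights $\ge3$ its differential $\delta'$ is dual to $1\otimes\partial$. We may thus compute obstruction groups from Lemma~\ref{lem.count} for the algebra $\Q$, tensored with $H$.

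\emph{Paths.} Set $Z_1=\varepsilon$. The curvature in weight $2$ is the local cocycle $\pm\varepsilon(a(b-Pb))$. It is exact by normalization, hence it has a local primitive, and this gives $Z_2$. Lemmas~\ref{lem.obs}(a) and~\ref{lem.count}(a) extend $Z$ to all paths.

\emph{Polygons.} The element $T_Z$ is local and its component of arity one is $PL$. By Lemma~\ref{lem.trace}, $\tr T_Z$ has a local primitive. We average it under reflection and apply Lemma~\ref{lem.poly}.

\emph{Branched graphs.} Let $\fj^\loc\subset\fg^\loc$ be the ideal of forms vanishing on paths and polygons. The group $\mathcal O^2(\fj^\loc)$ is dual to homology in degree $-1$, which is zero by Lemma~\ref{lem.count}(b). We conclude by Lemma~\ref{lem.obs}(a).
\end{proof}

\section{From graphs to forms via sheaves}\label{sec.sheaf}

\subsection{The sheaf of graphs}

\begin{thrm}\label{thm.model}
Let $M$ be a closed connected oriented topological manifold of dimension $n\ge3$. For any local normalized pair $(\tau,Z)$ on $\Omega$, we have $\Graphs^Z_\Omega\simeq\APL(\Conf(M))$.
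\end{thrm}

For a graph $\Gamma$ with vertex set $V$, let $D_\Gamma\subset M^V$ be the subspace on which adjacent vertices coincide. Let $N(S)\subset\Graphs^Z_\Omega(S)$ be spanned by the reduced graphs $\Gamma$ whose label vanishes near $D_\Gamma$.

\begin{lem}\label{lem.quot}
The subspace $N(S)$ is a dg ideal, and the projection to $\Graphs^\loc(S)\coloneqq\Graphs^Z_\Omega(S)/N(S)$ is a quasi-isomorphism.
\end{lem}

\begin{proof}
Stability under products, contractions and the differential of labels is clear. Suppose that the label $f$ vanishes near $D_\Gamma$, and split an edge $e=e_{uv}$. Since $\tau$ is local and $D_\Gamma=D_{\Gamma\setminus e}\cap\{x_u=x_v\}$, the label $\tau_{uv}f$ vanishes near $D_{\Gamma\setminus e}$. It may happen that $\Gamma\setminus e=\Gamma'\sqcup\gamma$, where $\gamma$ has no external vertex. By compactness the label then vanishes on a product of neighborhoods of $D_{\Gamma'}$ and $D_\gamma$. Since $Z$ is local, evaluating $\gamma$ leaves a label which vanishes near $D_{\Gamma'}$. So $N(S)$ is a dg ideal.

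In the quotient, the labels of $\Gamma$ are the sections over $D_\Gamma\cong M^{\pi_0\Gamma}$ of a soft resolution of $\Q$. Hence the page $\EE^1$ of the quotient consists of graphs with one label in $H$ per component. The projection from~\eqref{eq.ss} multiplies the labels in each component. It is onto, so the differential is again $\partial$. Lemma~\ref{lem.rooted} for the algebra $\Q$ gives $\EE^2=\bigoplus_\pi H^{\otimes\pi}\otimes\enV\langle\pi\rangle=\GG H(S)$, and the projection induces the identity on $\EE^2$.
\end{proof}

The CDGA $\Graphs^\loc(S)$ is an algebra over $\Omega^{\otimes S}$, through the labels of external vertices. It is therefore the algebra of global sections of a soft sheaf of CDGAs $\cG_S$ on $M^S$. Let $j\colon\Conf_S(M)\to M^S$ be the inclusion.

\begin{lem}\label{lem.stalk}
The maps $\Q\to j^*\cG_S$ and $\cG_S\to j_*j^*\cG_S$ are quasi-isomorphisms of sheaves.
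\end{lem}

\begin{proof}
Let $x\in M^S$, and let $\pi_x$ be the partition of $S$ given by equality of coordinates. For a reduced graph $\Gamma$, the projection $D_\Gamma\to M^S$ is a closed embedding. So the stalk of the labels of $\Gamma$ is quasi-isomorphic to $\Q$ if the partition of $\Gamma$ refines $\pi_x$, and it is zero otherwise. The page $\EE^1$ of the stalk $\cG_{S,x}$ is thus the quotient of~\eqref{eq.ss} spanned by these unlabeled graphs. By Lemma~\ref{lem.rooted}, its page $\EE^2$ is the sum of the $\enV\langle\pi\rangle$ over the refinements $\pi$ of $\pi_x$. This proves the first claim, and it shows that
\[ \dim H(\cG_{S,x})\le\prod_{B\in\pi_x}(\#B)!. \]

Choose disjoint open disks $U_B$ around the distinct coordinates of $x$, and let $U=\prod_BU_B^B$. By the first claim, the sections of $j_*j^*\cG_S$ over $U$ compute the cohomology of $\prod_B\Conf_B(U_B)$. Shrinking the disks radially, we see that the cohomology of the stalk at $x$ is $\bigotimes_B\enV(B)$. It has dimension $\prod_B(\#B)!$. So it suffices to show that the algebra morphism $H(\cG_{S,x})\to\bigotimes_B\enV(B)$ reaches each generator $\omega_{uv}$.

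On $U_B\times U_B$, write $\tau=d\psi$ for a section $\psi$ of the sheaf of $(\Omega\otimes\Omega)^\sharp$. The restriction of $\psi$ to $\Conf_2(U_B)$ is closed. The connecting homomorphism sends it to the local cohomology class of $\tau$, a nonzero multiple of the Thom class. So $\psi$ generates $H^{n-1}(\Conf_2(U_B))$. For $u,v\in B$, the section $\psi_{uv}-e_{uv}$ of $\cG_S$ over $U$ is a cocycle. The section $e_{uv}$ vanishes wherever the points $u$ and $v$ are distinct. Hence this cocycle restricts to $\psi_{uv}$, which represents a nonzero multiple of $\omega_{uv}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.model}]
Let $\mathcal A$ be the sheafification of $\APL$ on $\Conf_S(M)$. We have CDGA morphisms, natural for injections of $S$:
\begin{multline*}
\Graphs^Z_\Omega(S)\to\cG_S(M^S)\to\cG_S(\Conf_S(M))\\
\to(j^*\cG_S\otimes\mathcal A)(\Conf_S(M))\gets\APL(\Conf_S(M)).
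\end{multline*}
The first is a quasi-isomorphism by Lemma~\ref{lem.quot}. The sheaves $j_*j^*\cG_S$ and $j^*\cG_S\otimes\mathcal A$ admit partitions of unity, so they are soft. The second and third maps are therefore quasi-isomorphisms by Lemma~\ref{lem.stalk}. The last one induces the isomorphism between the singular cohomology and the sheaf cohomology of a manifold.
\end{proof}

\subsection{Proof of the conjecture}

\begin{thrm}[Precise version of Theorem~\ref{thm.A}]\label{thm.Abis}
Let $M$ be a closed connected orientable topological manifold of dimension $n\ge3$ with $H^1(M;\Q)=0$. For any rational Poincar\'e duality model $A$ of $M$, we have $\GG A\simeq\APL(\Conf(M))$ as FI-CDGAs.
\end{thrm}

\begin{proof}
Adding contractible generators to a Sullivan model of $M$ gives surjective quasi-isomorphisms $A\gets R\to\Omega$. Choose $\varepsilon$ on $\Omega$ cohomologous on $R$ to $(Z_A)_1$, and take a local pair $(\tau,Z)$ from Theorem~\ref{thm.exists}. Pull both pairs back to $R$. If they are equivalent, then Proposition~\ref{prop.GA}, Lemma~\ref{lem.inv} and Theorem~\ref{thm.model} give
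\[ \GG A\simeq\Graphs_A^{Z_A}\simeq\Graphs_R^{Z_A}\simeq\Graphs_R^{Z}\simeq\Graphs_\Omega^Z\simeq\APL(\Conf(M)). \]
For $n\ge4$ they are equivalent by Proposition~\ref{prop.rigid}.

For $n=3$ we adjust $Z$. Suppose that an equivalence $\Phi$ matches the two cocycles $\tau$ and makes $\Phi(Z)$ agree with $Z_A$ in weights $<p$. Proposition~\ref{prop.rigid}(a) gives this for $p=3$. The next obstruction lies in $\mathcal O^1(\fg_{\ge3})$. By Lemma~\ref{lem.count}(c), this group comes from unlabeled branched graphs, so $\mathcal O^1(\fj^\loc)$ surjects onto it. Represent a preimage of the obstruction by $x\in\fj^\loc_p$, with $\delta_0x=0$ and $\delta'x=-\delta_0x'$ for some $x'\in\fj^\loc_{p+1}$. The curvature of $Z-x-x'$ has weight $\ge p+2$. By Lemma~\ref{lem.obs}(a), there is a local partition function equal to $Z-x$ in weights $\le p$. Replacing $Z$ by it changes $\Phi(Z)$ by $-x$ in weights $\leq p$, and so kills the obstruction. Lemma~\ref{lem.obs}(b) then gives agreement in weight $p$. Both $Z$ and $\Phi$ stabilize in each weight, so in the limit the pairs are equivalent.
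\end{proof}

\begin{coro}\label{cor.main}
Let $M$ be a simply connected closed topological manifold of positive dimension, with a rational Poincar\'e duality model $A$. Then $\GG A(k)$ is a rational model of $\Conf_k(M)$. In particular, the rational homotopy type of $M$ determines that of $\Conf_k(M)$.
\end{coro}

\begin{proof}
The only case not covered by Theorem~\ref{thm.Abis} is $M=\mathbb{CP}^1$. There $A=H^*(M)$ necessarily, and the statement is Kriz's~\cite{Kri94}. Rationally equivalent simply connected closed manifolds have a common Poincar\'e duality model by~\cite[Theorem 1.1]{LS08a}.
\end{proof}

\section{Manifolds with arbitrary fundamental group}\label{sec.pi}

When $H^1\ne0$, Proposition~\ref{prop.rigid} leaves one invariant to compare, namely the value of $Z$ on polygons. We first express it in terms of traces.

\subsection{A secondary trace}

Let $E^\flat$ be the complex of sequences in $E$, modulo those which are eventually zero. Evaluation at the integers maps $E^\sharp$ to $E^\flat$. The following definitions apply to constant elements, and to elements whose components are such sequences.

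Let $R$ be as in Section~\ref{sec.graphs}. A \textbf{traced element} is a pair $(T,y)$, where $T\in\ff(R,R)$ is Maurer--Cartan, $T_1$ induces the same map as $L$ on cohomology, and $y\in C(R)^\vee$ satisfies $\delta y=\tr T$. Our examples are $(T_Z,Z\circ\kappa)$ and $(T_Y,y_Y)$.

\begin{lem}\label{lem.D}
Let $(T,y)$ and $(T',y')$ be traced elements. Then $T'=e^\lambda\cdot T$ for some $\lambda$, and the cohomology class
\[ \mathsf D\bigl((T,y),(T',y')\bigr)\coloneqq[y'-y+\tr\lambda] \]
does not depend on $\lambda$. This difference is additive, and it vanishes on the two ends of a homotopy of traced elements.
\end{lem}

\begin{proof}
Enlarge $\ff=\ff(R,R)$ to $\ff^+$ by adding the finite rank endomorphisms in arity zero. Filter $(\ff^+,\delta_T)$ by arity. The first page is the Hochschild complex of $H$ with coefficients in $\End H$ (tensored with $\Q^\flat$ for sequences). It computes $\operatorname{Ext}_H(H,H)$, so it is exact in positive arities.

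After a first gauge transformation we have $T_1'=T_1$, and the successive approximations of Lemma~\ref{lem.obs}(b) produce $\lambda$. In the same way, every $\delta_T$-cocycle of $\ff$ equals $\delta_T\mu$ for some $\mu\in\ff^+$. Its trace is then a coboundary.

The cochain $y'-y+\tr\lambda$ is closed by~\eqref{eq.trgauge}. Since $\tr$ kills commutators, $e^\lambda\mapsto\tr\lambda$ is a group homomorphism. The stabilizer of $T$ consists of the exponentials of $\delta_T$-cocycles. This gives independence of $\lambda$ and additivity. Finally, a homotopy is the flow of a time-dependent gauge transformation $\lambda(r)$, read from its $dr$-component. The logarithm of the total gauge transformation has trace $\int_0^1\tr\lambda(r)\,dr$. Integrating the equation $\delta y=\tr T$ over the interval gives the last claim.
\end{proof}

Traced elements pull back along a surjective quasi-isomorphism $\rho$ with section $\iota$, by $(T,y)\mapsto(\iota\,T(\rho-)\,\rho,\ y\circ\rho)$. This is compatible with $\mathsf D$ and with the pullback of normalized pairs. Two sections are homotopic through sections, so the choice of $\iota$ does not affect $\mathsf D$.

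\subsection{Vanishing of the torsion}

Let $X\subset Y$ be a homotopy equivalence of connected finite simplicial complexes. Pull $(T_X,y_X)$ back to $\Omega(Y)$ and set
\[ \tors(Y,X)\coloneqq\mathsf D\bigl((T_X,y_X),(T_Y,y_Y)\bigr)\in H^0(C(\Omega(Y)))^\vee. \]
Here both traced elements are the constant ones of Lemma~\ref{lem.cells}.

\begin{prop}\label{prop.tors}
We have $\tors(Y,X)=0$.
\end{prop}

\begin{proof}
\emph{Choices.} Applying Lemma~\ref{lem.cells} to the homotopy~\eqref{eq.interp} shows that $\tors$ is independent of all choices. A parametrix carried by a rational subdivision is carried by the original complex, and the primitives of the small simplices add up to primitives for the large ones. So $\tors$ is invariant under rational subdivision. By Lemma~\ref{lem.D} it is additive for composite inclusions.

\emph{Excision.} Use on $X$ the restriction of the parametrix of $Y$. The kernel $J$ of $\Omega(Y)\to\Omega(X)$ is acyclic. In the splitting $\Omega(Y)=J\oplus\iota\Omega(X)$, the element $T_Y$ is block triangular, with diagonal blocks $T_Y|_J$ and $T_X$. Since $J$ is acyclic, the off-diagonal block is removed by a strictly triangular gauge transformation, whose trace is zero. For the same reason $T_Y|_J=e^\lambda\cdot0$ for some $\lambda\in\ff(\Omega(Y),J)$. Hence
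\[ \tors(Y,X)=\Bigl[\sum_{\sigma\not\subset X}y_\sigma+\tr\lambda\Bigr]. \]
Let $B$ be a connected complex with $Y\cap B=X$. Replacing $(Y,X)$ by $(Y\cup B,B)$ changes neither $J$ nor the simplices in this sum. Therefore
\begin{equation}\label{eq.exc}
\tors(Y\cup B,B)(\xi)=\tors(Y,X)(\xi|_Y).
\end{equation}

\emph{Simple equivalences.} For a simplex $\sigma$ we have $H^0(C(\Omega(\sigma)))=0$. By~\eqref{eq.exc}, $\tors$ vanishes for elementary simplicial expansions. Suppose that $X\subset Y$ has zero Whitehead torsion. By the $s$-cobordism theorem, a regular neighborhood of $Y$ in a large Euclidean space is also one of $X$~\cite{RS72}. So some subdivision of $(Y,X)$ lies in a complex which collapses simplicially onto each of $Y$ and $X$. Moving vertices slightly shows that this subdivision is isomorphic to a rational one. By additivity, $\tors(Y,X)=0$.

\emph{The general case.} Let $\xi\in H^0(C(\Omega(Y)))$, and let $\mathcal M\to\Omega(Y)$ be a minimal model. The cyclic complex of $\mathcal M$ is quasi-isomorphic to the sum of those of $\Q$ and of $\mathcal M^{>0}$~\cite[\S2.2]{Lod98}. So $\xi$ is represented by words in $\mathcal M^{>0}[1]$ of degree zero, that is, by words in $\mathcal M^1$. These involve a finitely generated Sullivan subalgebra generated in degree one. It is the Chevalley--Eilenberg algebra of a nilpotent Lie algebra $\mathfrak n$.

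The map from this subalgebra to $\Omega(Y)$ corresponds to a map $Y\to K(\exp\mathfrak n,1)$~\cite{Sul77}. The image $G$ of $\pi_1Y$ is finitely generated, nilpotent and torsion-free. Thus $\xi$ is pulled back along a map from $Y$ to the compact nilmanifold $B=K(G,1)$. After subdividing, replace $B$ by the simplicial mapping cylinder of $X\to B$, and glue it to $Y$ along $X$. Since $X\subset Y$ is a homotopy equivalence, $\xi$ is the restriction of a class on $Y\cup B$. The Whitehead group of a poly-infinite-cyclic group is zero~\cite{FH70}, so $B\subset Y\cup B$ is simple. Now~\eqref{eq.exc} gives $\tors(Y,X)(\xi)=0$.
\end{proof}

\subsection{Homotopy invariance}

\begin{thrm}[Precise version of Theorem~\ref{thm.B}]\label{thm.Bbis}
Let $M$ and $M'$ be homotopy equivalent closed connected orientable topological $n$-manifolds. Then $\APL(\Conf(M))\simeq\APL(\Conf(M'))$ as FI-CDGAs.
\end{thrm}

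\begin{proof}[Proof for $n\ge4$]
Take $X\to M$ and $X'\to M'$ as in Section~\ref{sec.supp}. After subdividing, let $Y\supset X,X'$ be the simplicial mapping cylinder of a homotopy equivalence, and let $R=\Omega(Y)$. Choose local normalized pairs $(\tau,Z)$ and $(\tau',Z')$ whose weight one parts are cohomologous on $R$, and pull them back to $R$. By Proposition~\ref{prop.rigid}(a), an equivalence $\Phi$ matches $\tau'$ with $\tau$, and $\Phi(Z')$ with $Z$ on paths. Then $T_{\Phi(Z')}=T_Z$. Equivalences are realized by homotopies, so the cocycle $c=(\Phi(Z')-Z)\circ\kappa$ represents
\[ \mathsf D\bigl((T_Z,Z\circ\kappa),(T_{Z'},Z'\circ\kappa)\bigr). \]

Let $\xi\in H^0(C(R))$ map to zero in both $H^0(C_M)$ and $H^0(C_{M'})$. We compute $c(\xi)$ by additivity along the chain
\[ (T_Z,Z\circ\kappa),\quad(T_{X_\nu},y_{X_\nu})_\nu,\quad(T_{Y_\nu},y_{Y_\nu})_\nu,\quad(T_{X'_\nu},y_{X'_\nu})_\nu,\quad(T_{Z'},Z'\circ\kappa). \]
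By Lemma~\ref{lem.trace}, the first difference is represented by $y_{X_\nu}-Z\circ\kappa+\tr\lambda$ with $\lambda$ local. The support of this cocycle shrinks to the diagonal, so it factors through $C_M$ and kills $\xi$. The same holds for the last difference. The two middle ones vanish by Proposition~\ref{prop.tors}. Thus $c(\xi)=0$.

It follows that $[c]$ factors through $H^0(C_M)\oplus H^0(C_{M'})$. By~\eqref{eq.germ}, $c$ is cohomologous to $c_1-c_2$, for cocycles $c_1$ and $c_2$ which are local over $M$ and $M'$ respectively. Since $c$ is reflection-invariant, we may average them. Add $c_1$ to $Z$ and $c_2$ to $Z'$ on polygons, and extend to new local partition functions by Theorem~\ref{thm.exists}.

On paths and polygons, this changes $\Phi(Z')$ exactly by $c_2$. Indeed, a translation changes a polygon by products of paths, and the forms on polygons are central. So $\Phi(Z')-Z$ is now zero on paths and exact on polygons. A gauge transformation makes it zero on both. The pairs are then equivalent by Proposition~\ref{prop.rigid}(b), and we conclude by Lemma~\ref{lem.inv} and Theorem~\ref{thm.model}.
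\end{proof}

\begin{proof}[Proof for $n\le3$]
For $n\le2$ the manifolds are homeomorphic. For $n=3$, orient them so that the equivalence has degree one. Let $M_0$ and $M_0'$ be obtained by deleting the prime summands with finite fundamental group. By uniqueness of free product decompositions, the equivalence preserves the number of summands $S^1\times S^2$, and it matches the groups of the aspherical summands up to conjugacy. It preserves their orientations, which are the components of the fundamental class in $H_3(\pi_1;\Z)$. By geometrization, a homotopy equivalence of closed orientable aspherical $3$-manifolds is homotopic to a homeomorphism~\cite[Chapter 2]{AFW15}. So $M_0\cong M_0'$, and it suffices to compare $M$ with $M_0$.

The pinch map $q\colon M\to M_0$ has rationally acyclic fibers. Let $U\subset\Conf_S(M)$ be the preimage of $\Conf_S(M_0)$. The map $U\to\Conf_S(M_0)$ is a rational cohomology isomorphism by the Vietoris--Begle theorem. In $M^S$, the complement of $\Conf_S(M)$ is the union of the sets $\{x_u=x_v\}$, and that of $U$ is the union of the sets $\{qx_u=qx_v\}$. Corresponding intersections map to the same diagonal of $M_0^S$ with rationally acyclic fibers. By Mayer--Vietoris and Poincar\'e duality, $U\subset\Conf_S(M)$ is also a rational cohomology isomorphism. Both maps are natural in $S$.
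\end{proof}

\section{Outlook}\label{sec.outlook}

We have not treated nonorientable manifolds, nor the action of the little disks operad, for which see~\cite{Idr19,Wil23}. Our results also do not settle the integral homotopy invariance conjecture for simply connected manifolds. Characteristic zero is essential to our degree count, which uses that coinvariants under the automorphisms of a graph are exact.

\appendix
\small
\section{Glossary of notation}

\begin{itemize}[nosep]
\item[] $\GG A(S)$: Lambrechts--Stanley CDGA (Section~\ref{sec.back})
\item[] $E^\sharp$, $E^\flat$: families and sequences in $E$ (Sections~\ref{sec.back} and~\ref{sec.pi})
\item[] $\mathcal O^i(\fj)$: obstruction groups (Section~\ref{sec.back})
\item[] $\ff(R,E)$, $C(R)$, $\tr$: finite rank cochains, cyclic complex, trace (Section~\ref{sec.back})
\item[] $(\tau,Z)$, $\Graphs_R^Z$: diagonal cocycle and partition function, reduced graphs (Section~\ref{sec.graphs})
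\item[] $T_Z$, $\kappa$: operators defined by paths, map to polygons (Section~\ref{sec.poly})
\item[] $\Omega$, $C_M$: forms on a disk bundle over $M$, germs of cyclic chains (Section~\ref{sec.supp})
\item[] $(T_Y,y_Y)$: traced element of a triangulation (Section~\ref{sec.carried})
\item[] $\cG_S$: sheaf of graphs on $M^S$ (Section~\ref{sec.sheaf})
\end{itemize}

\end{document}
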